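# The sharp well-posedness threshold for the cubic Schrödinger equation on the disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic nonlinear Schrödinger equation on the unit disc, with Dirichlet boundary condition and no symmetry assumption, is uniformly locally well-posed in $H^s$ for $s>1/3$. The previous range was $s>2/3$, and uniform well-posedness is known to fail for $s<1/3$. The result follows from linear and bilinear $L^4$ Strichartz estimates that are optimal up to an $\varepsilon$ loss.

## 1. Introduction

Let $\Delta$ be the Dirichlet Laplacian on the unit disc $\mathbb D$, and let $H^s$ be the domain of $(-\Delta)^{s/2}$. Consider
$$i\partial_tu+\Delta u=\pm|u|^2u,\qquad u(0)=u_0\in H^s. \tag{1.1}$$
The problem is *uniformly well-posed* if, on each bounded subset of $H^s$, the flow exists for a common time and is uniformly continuous. We say that $f$ has *frequency $N$* if it is spectrally supported in $N\le\sqrt{-\Delta}<2N$.

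### Previous results

The threshold for uniform well-posedness is $0$ on the flat torus [3] and $1/4$ on the sphere [7]. On any closed surface it is at most $1/2$ [6]. For the disc, the best results I know are the following.

* Burq, Gérard and Tzvetkov [5] proved that uniform continuity fails for $s<1/3$, because of whispering gallery modes.
* Blair, Smith and Sogge [2] proved the $L^4_{t,x}$ Strichartz estimate with a loss of $1/3$ derivative.
* Jiang [11] proved the bilinear estimate (1.2) below with exponent $2/3+\varepsilon$, and uniform well-posedness for $s>2/3$.
* For radial data, Tzvetkov [15] proved the bilinear estimate with exponent $\varepsilon$.

Ivanovici [10] obtained better estimates in a model convex domain, on time intervals of length $1/N$. However, adding up even lossless estimates on such intervals would give only the loss $1/4$ and the range $s>1/2$. Chabert [8] recently studied the related problem of $L^4$ bounds for spectral projectors on the disc, away from glancing.

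### New results

**Theorem 1.** *Let $f,g$ have frequencies $N\ge M$. For every $\varepsilon>0$,*
$$\|e^{it\Delta}f\;e^{it\Delta}g\|_{L^2([0,1]\times\mathbb D)}\le C_\varepsilon M^{1/3+\varepsilon}\|f\|_2\|g\|_2. \tag{1.2}$$
*In particular, $e^{it\Delta}$ maps $H^s$ to $L^4([0,1]\times\mathbb D)$ for $s>1/6$. Neither $1/3$ nor $1/6$ can be lowered.*

**Theorem 2.** *Let $1/3<s<1$. There is $b>1/2$ such that for each $R$ there is $T>0$ with the following property. If $\|u_0\|_{H^s}\le R$, then (1.1) has a unique solution in the Bourgain space $X^{s,b}_T\subset C([-T,T];H^s)$. The solution map is Lipschitz on this ball.*

Together with [5] and [11], this shows that **the threshold on the disc is exactly $1/3$**. The endpoint $s=1/3$ is not treated.

### Method

The starting point is Tzvetkov's idea in [15]: expand in Bessel modes, replace the eigenvalues by an explicit model with bounded error, and combine size estimates for Bessel functions with a count of resonances. For radial data the count is a divisor bound.

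In general the eigenvalues form a two-parameter family, and we replace the divisor bound by two uses of Bourgain–Demeter decoupling [4]. The radial oscillation of the modes splits the spectrum into small boxes (§5). The quantization rule for Bessel zeros then controls the resonances within each box (§4). Finally, transversality removes the high frequency from the bilinear bound (§6).

Throughout, $\varepsilon>0$ is arbitrarily small and may change from line to line. Implicit constants may depend on $\varepsilon$ and on the implicit constants in the hypotheses.

## 2. Bessel modes

A *mode* is a pair $\xi=(n,k)\in\mathbb Z\times\mathbb N$. Let $\lambda=j_{|n|,k}$ be the $k$-th positive zero of $J_{|n|}$, and put
$$y=\frac{|n|}{\lambda},\qquad E=\lfloor\lambda^2\rfloor,\qquad \gamma_\xi=(n,E),\qquad R_\xi(r)=\frac{\sqrt2\,J_{|n|}(\lambda r)}{|J_{|n|}'(\lambda)|}.$$
The functions $(2\pi)^{-1/2}e^{in\theta}R_\xi(r)$ form an orthonormal eigenbasis. The reflection $\theta\mapsto-\theta$ lets us assume $n\ge0$ in linear estimates.

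We use the following classical bounds [12, 13]:
$$j_{n,1}-n\sim(1+n)^{1/3},\qquad j_{n,k+1}-j_{n,k}\ge1, \tag{2.1}$$
$$|J_n(x)|\lesssim(1+n)^{-1/3}\exp\big(-c(n-x)_+(1+n)^{-1/3}\big)\qquad(x\ge0). \tag{2.2}$$
We also use Bernstein's inequality $\|f\|_\infty\lesssim N\|f\|_2$ at frequency $N$. It follows from the bound $(4\pi t)^{-1}$ for the Dirichlet heat kernel.

For dyadic $N\ge2$ and dyadic $\varphi\le1$, define the *class*
$$\Gamma(N,\varphi)=\{\xi:\ n\ge0,\ N\le\lambda<2N,\ \varphi^2/4<1-y\le\varphi^2\},\qquad K=N\varphi^3.$$
By (2.1), every nonempty class has $K\gtrsim1$. On a given set of modes, $\operatorname{osc}$ denotes the maximum of a quantity minus its minimum.

### Periodization

Write
$$e^{-it\lambda^2}=e^{-itE}\sum_{m\ge0}\frac{(-it)^m(\lambda^2-E)^m}{m!}.$$
Multiplication by $(\lambda^2-E)^m$ is a contraction on $\ell^2$. It therefore suffices to prove our estimates for
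$$u(z,r)=\sum_\xi c_\xi e^{i\gamma_\xi\cdot z}R_\xi(r),\qquad z=(\theta,-t)\in\mathbb T^2, \tag{2.3}$$
in terms of $\|c\|=\|c\|_{\ell^2}$. Norms in $r\in[0,1]$ use the measure $r\,dr$. The points $\gamma_\xi\in\mathbb Z^2$ are distinct by (2.1).

### The oscillatory region

For $x>n$, put $Q=x^2-n^2$ and $S_n(x)=\sqrt Q-n\arccos(n/x)$. If $x-n\gtrsim(1+n)^{1/3}$, then
$$\begin{gathered}H^{(1)}_n(x)=\sqrt{2/\pi}\;Q^{-1/4}e^{iS_n(x)-i\pi/4}(1+e_n(x)),\\ |e_n|\lesssim x^2Q^{-3/2}\lesssim1,\qquad |e_n'|\lesssim(x-n)^{-1}.\end{gathered} \tag{2.4}$$
Indeed, in the variable $\log x$, Bessel's equation is $v''+Qv=0$. The Liouville–Green theorem [12, Ch. 6, Thm. 2.2], normalized at infinity, bounds $|e_n|$ and $xQ^{-1/2}|e_n'|$ by $e^V-1$, where
$$V\lesssim\int_x^\infty t^3(t^2-n^2)^{-5/2}\,dt\lesssim x^2Q^{-3/2}.$$

Take $x=\lambda$ for a mode in $\Gamma(N,\varphi)$. Since $\operatorname{Re}H_n^{(1)}(\lambda)=0$, there is an integer $\kappa=\kappa_\xi$ such that
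$$S_n(\lambda)=\lambda g(y)=\pi(\kappa-\tfrac14)+O(1/K),\qquad g(y)=\sqrt{1-y^2}-y\arccos y. \tag{2.5}$$
On the class we have $g\lesssim\varphi^3$, $|g'|\lesssim\varphi$, $g''\sim\varphi^{-1}$ and $|g'''|\lesssim\varphi^{-3}$.

The Wronskian identity gives
$$|J_n'(\lambda)|=\frac2{\pi\lambda|H_n^{(1)}(\lambda)|}\gtrsim(\varphi/N)^{1/2}. \tag{2.6}$$
Consequently,
$$|R_\xi(r)|\lesssim\varphi^{-1}\quad\text{if }1-r\le\varphi^2/8, \tag{2.7}$$
$$|R_\xi(r)|\lesssim\varphi^{-1}\big(1+N^{2/3}(1-r)\big)\quad\text{for all }r\in[0,1], \tag{2.8}$$
$$|R_\xi(r)|\lesssim\varphi^{-1}e^{-c(1-r)/\varphi^2}\quad\text{if }1-r\ge2\varphi^2. \tag{2.9}$$
Here (2.7) follows from (2.4). For the other two, note that (2.2) gives $|R_\xi|\lesssim\varphi^{-1}K^{1/2}$ times the exponential factor there, and that $N^{2/3}=K^{2/3}\varphi^{-2}$.

Finally, the energy identity gives $n^2\int r^{-2}R_\xi^2\,r\,dr\le\lambda^2$. Hence
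$$\int_0^1(1-r)R_\xi^2\,r\,dr\lesssim\varphi^2. \tag{2.10}$$

## 3. Decoupling tools

For a finite set $\Gamma$ of modes, let $\Lambda_p(\Gamma)$ be the best constant in
$$\Big\|\sum_{\Gamma}c_\xi e^{i\gamma_\xi\cdot z}\Big\|_{L^p(\mathbb T^2)}\le\Lambda_p(\Gamma)\|c\|.$$

**Flat decoupling.** Suppose that $\Gamma\subset\Gamma(N,\varphi)$ has $\operatorname{osc}\lambda\lesssim a$, and let $a'\ge1$. Cut the range of $E$ into intervals of length $Na'$. This gives $J\lesssim1+a/a'$ pieces, each with $\operatorname{osc}\lambda\lesssim a'$. For the corresponding trigonometric polynomials,
$$\Big\|\sum_jf_j\Big\|_4^4\lesssim\sum_l\Big\|\sum_{i+j=l}f_if_j\Big\|_2^2\le J\Big(\sum_j\|f_j\|_4^2\Big)^2. \tag{3.1}$$

**The Bourgain–Demeter theorem** [4, Thm. 1.1 and §7]. Let $d\in\{1,2\}$, $p_1=6$ and $p_2=4$. Suppose that $h$ satisfies, on a cube of side $O(1)$ in $\mathbb R^d$,
$$\pm\nabla^2h\ge c\,\mathrm{Id},\qquad|\nabla^2h|+|\nabla^3h|\le C. \tag{3.2}$$
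Partition the cube into cubes $\tau$ of side $\delta$. If $\widehat{f_\tau}$ is supported in the $O(\delta^2)$-neighbourhood of the graph of $h$ over $\tau$, then
$$\Big\|\sum f_\tau\Big\|_p\lesssim\delta^{-\varepsilon}\Big(\sum\|f_\tau\|_p^2\Big)^{1/2},\qquad2\le p\le p_d. \tag{3.3}$$

Inequality (3.3) also holds for a trigonometric polynomial $f$ on $\mathbb T^m$, whenever an affine map $\mathbb R^m\to\mathbb R^{d+1}$ sends its frequencies into that neighbourhood. To see this, let $L$ be the linear part of the map. Apply (3.3) to $w\mapsto f(z+L^Tw)$ times a Schwartz function with very small Fourier support, and integrate in $z$.

We need a version with a varying phase. The iteration is in the spirit of Pramanik–Seeger [14] and Beltran–Hickman–Sogge [1].

**Lemma 3.** *Let $p=p_d$ and $D\ge1$, and let $U\subset\mathbb R^d$ be a cube of side $\delta_0\lesssim1$. Let $h(s,\eta)$ be smooth on $[0,1]\times U$. Assume that it satisfies (3.2) in $\eta$, uniformly in $s$, and that $|\partial_s\nabla_\eta^2h|\le C$. Let $\eta_\xi\in U$ be an affine function of $\gamma_\xi$. Suppose that $\Phi_\xi$ is real, with*
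$$\Phi_\xi'(s)=Dh(s,\eta_\xi)+O(1),\qquad\text{and that}\quad\|b_\xi\|_{C^1}\lesssim1.$$
*Then*
$$\Big\|\sum_\Gamma c_\xi b_\xi(s)e^{i\gamma_\xi\cdot z+i\Phi_\xi(s)}\Big\|_{L^p(\mathbb T^2\times[0,1])}\lesssim(2+D\delta_0^2)^\varepsilon\sup_\tau\Lambda_p(\{\xi\in\Gamma:\eta_\xi\in\tau\})\,\|c\|,$$
*where $\tau$ runs over cubes of side $D^{-1/2}$.*

*Proof.* Absorb the $O(1)$ term into $b_\xi$. Writing $b_\xi(s)=b_\xi(0)+\int_0^sb_\xi'$ and using Minkowski's inequality, we reduce to $b_\xi=1$.

We use two facts about $L^p(\mathbb T^2)$.

* Multiplying the coefficients by $e^{i(\text{affine in }\eta)}$ is an isometry.
* Consider frequencies with $\eta$ in a given cube. A multiplier $m(\eta)$ has norm bounded by a constant times the $C^2$ norm of $m$, rescaled to the unit cube. This follows by extending $m$ and expanding it in an absolutely convergent Fourier series.

Let $F_\tau$ be the part of the sum belonging to a cube $\tau$ of side $\delta$, and suppose that $T=(D\delta^2)^{1/2}$ is large. By the first fact, we may subtract from $h(s,\cdot)$ its first-order Taylor polynomial at the centre of $\tau$. After rescaling $\tau$ to the unit cube, the phase becomes $T^2\int_0^s\tilde h(s',\eta)\,ds'$. Here $\tilde h$ satisfies (3.2), and $\tilde h$ and $\partial_s\tilde h$ are bounded in $C^2_\eta$.

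Split $[0,1]$ into intervals $I$ of length $\sim1/T$, and choose $s_I\in I$. On $I$, the phase equals its value at $s_I$, plus
$$T^2(s-s_I)\tilde h(s_I,\eta),$$
plus an error bounded in $C^2_\eta$. By the second fact, removing the error changes the norms on $\mathbb T^2\times I$ of $F_\tau$ and of its subsums by bounded factors. Call the resulting sum $G$.

Apply (3.3) to $G$ as above, with a band-limited Schwartz cutoff in $s$ adapted to $I$. This decouples $G$ into pieces $G_{\tau'}$, where $\tau'$ has relative side $\sim T^{-1/2}$. The right-hand side carries a Schwartz weight in $s$. The two facts give
$$\|G_{\tau'}(s)\|_{L^p_z}\lesssim(1+T|s-s'|)^2\|G_{\tau'}(s')\|_{L^p_z},$$
so the weight can be removed. Thus
$$\|F_\tau\|_{L^p(\mathbb T^2\times I)}\le C_\varepsilon T^\varepsilon\Big(\sum_{\tau'}\|F_{\tau'}\|^2_{L^p(\mathbb T^2\times I)}\Big)^{1/2}.$$
By Minkowski's inequality, the same holds with $[0,1]$ in place of $I$.

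This step replaces $T$ by about $T^{1/2}$. After $O(\log\log(10+D\delta_0^2))$ steps the cubes have side $O(D^{-1/2})$, and the total loss is $\lesssim(2+D\delta_0^2)^{2\varepsilon}$. On each final cube, apply the definition of $\Lambda_p$ at each $s$. ∎

## 4. Exponential sums over Bessel zeros

In this section $\Gamma\subset\Gamma(N,\varphi)$ and $M\ge2$.

**Lemma 4.** *There is $\varphi_0>0$ such that, for $\varphi\le\varphi_0$:*

1. *$S_n(\lambda)=\pi k+O(1)$;*
2. *if $k$ is constant on $\Gamma$ and $\operatorname{osc}n\lesssim M$, then $\Lambda_6(\Gamma)\lesssim M^\varepsilon$.*

*For every $\varphi$,*
$$\Lambda_3(\Gamma(N,\varphi))\lesssim N^\varepsilon K^{1/3}. \tag{4.1}$$

*Proof.* Olver's expansion [13, §10.21(viii)] states that, uniformly in $k$,
$$j_{n,k}=nZ(n^{-2/3}a_k)+O(1/n).$$
Here $a_k<0$ are the zeros of the Airy function, and $Z(\zeta)$ is defined for $\zeta\le0$ by
$$\tfrac23|\zeta|^{3/2}=\sqrt{Z^2-1}-\operatorname{arcsec}Z.$$
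The function $Z$ is smooth at $0$, with $Z(0)=1$ and $Z'(0)\ne0$. Since $S_n$ is $1$-Lipschitz and $\frac23|a_k|^{3/2}=\pi k+O(1)$, we get (1).

For fixed $k$ we have $E=F(n)+O(1)$, where $F(\nu)=\nu^2Z(\nu^{-2/3}a_k)^2$. For $\nu\sim N$ we have $\nu^{-2/3}|a_k|\lesssim\varphi^2$. Hence $F''=2+O(\varphi^2)$ and $F'''=O(1/N)$. Rescale an interval of length $L\lesssim\min(M,N)$ containing the values of $n$, and apply (3.3) with $d=1$ and $\delta=1/L$. Each piece contains $O(1)$ modes. This proves (2).

If $\varphi\le\varphi_0$, then by (1) only $O(K)$ values of $k$ occur in the class. By (2), $\Lambda_4^2\lesssim N^\varepsilon K$. If $\varphi>\varphi_0$, the same bound follows from $\Lambda_4^4\lesssim\#\Gamma(N,\varphi)\lesssim N^2$. Now use $\|f\|_3^3\le\|f\|_2\|f\|_4^2$. ∎

### Linearization

Fix a mode in $\Gamma$ with parameters $\lambda_0,y_0$. Put
$$\omega=\sqrt{1-y_0^2}\sim\varphi,\qquad G(y)=g(y)-g(y_0)-g'(y_0)(y-y_0).$$
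Since $g(y_0)-y_0g'(y_0)=\omega$, formula (2.5) becomes
$$\pi(\kappa-\tfrac14)-g'(y_0)n=\omega\lambda+\lambda G(y)+O(1/K). \tag{4.2}$$
Define two affine functions of $\gamma=(n,E)$:
$$\tilde\lambda=\lambda_0+\frac{E-\lambda_0^2}{2\lambda_0},\qquad\tilde y=y_0+\frac{n-y_0\tilde\lambda}{\lambda_0}.$$
Then $|\lambda-\tilde\lambda|\lesssim(1+(\operatorname{osc}\lambda)^2)/N$. If $\operatorname{osc}\lambda\lesssim\varphi^{-2}$, comparison with $y=y_0+(n-y_0\lambda)/\lambda$ gives
$$|y-\tilde y|\lesssim\frac{\operatorname{osc}y}{N\varphi^2}+\frac1{(N\varphi^2)^2}. \tag{4.3}$$

### Adding a frequency variable

Let $\Lambda_p^*(\Gamma)$ be the analogue of $\Lambda_p(\Gamma)$ on $\mathbb T^3$, for the frequencies $(n,E,\kappa)$. Clearly $\Lambda_p^*\lesssim\Lambda_p$. Conversely,
$$\Lambda_p(\Gamma)\lesssim\Lambda_p^*(\Gamma)\quad\text{if }\operatorname{osc}\lambda\lesssim(N/\varphi)^{1/2}\text{ and }\operatorname{osc}y\lesssim(\varphi/N)^{1/2}. \tag{4.4}$$
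Indeed, under these conditions (4.2) shows that $\kappa_\xi$ is an affine function of $\gamma_\xi$ plus a bounded error $\epsilon_\xi$. Put
$$F(z,x)=\sum c_\xi e^{i\gamma_\xi\cdot z+i\epsilon_\xi x}.$$
Translating in $z$, we see that $F$ and $\partial_xF$ have $L^p(\mathbb T^2\times[0,2\pi])$ norms $\lesssim\Lambda_p^*\|c\|$. The fundamental theorem of calculus in $x$ then bounds $\|F(\cdot,0)\|_p$.

**Lemma 5.**

*(a) Suppose that $\operatorname{osc}\lambda\lesssim\varphi^{-2}$, $\operatorname{osc}y\lesssim(\varphi/N)^{1/2}$ and $\operatorname{osc}n+\operatorname{osc}\lambda\lesssim M$. Then $\Lambda_6(\Gamma)\lesssim M^\varepsilon$.*

*(b) Suppose that $1\lesssim m\lesssim K^{1/2}$, $\operatorname{osc}y\lesssim m/(N\varphi)$ and $\operatorname{osc}\lambda\lesssim N\varphi/m$. Then $\Lambda_4(\Gamma)^4\lesssim N^\varepsilon K^{1/2}$.*

*Proof.* (a) Assume first that $\operatorname{osc}y\lesssim1/(N\varphi)$. If $\varphi>\varphi_0$, then $\Gamma$ has $O(1)$ elements. Otherwise $\operatorname{osc}(\lambda g(y))\lesssim1$. So only $O(1)$ values of $k$ occur, and Lemma 4 applies.

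This covers bounded $K$, because $(\varphi/N)^{1/2}=K^{1/2}/(N\varphi)$. Now let $K$ be large. By (4.3), $|y-\tilde y|\lesssim(N\varphi K^{1/2})^{-1}$. It follows that
$$\omega\lambda=\omega\tilde\lambda+O(1/K),\qquad\lambda G(y)=\lambda_0G(\tilde y)+O(1/K).$$
By (4.2), an affine function of $(n,E,\kappa)$ therefore equals $\lambda_0G(\tilde y)+O(1/K)$.

The values of $\tilde y$ lie within distance $\beta=\operatorname{osc}y+C/(N\varphi)$ of $y_0$. We have $\beta\lesssim\varphi^2K^{-1/2}$ and $N\varphi\beta\lesssim M$. The function $h(\eta)=\varphi\beta^{-2}G(y_0+\beta\eta)$ satisfies (3.2). In this normalization the error $O(1/K)$ becomes $O((N\varphi\beta)^{-2})$.

Apply (4.4), and then (3.3) on $\mathbb T^3$ with $d=1$ and $\delta=(N\varphi\beta)^{-1}$. At cost $M^\varepsilon$, we reach pieces with $\operatorname{osc}y\lesssim1/(N\varphi)$. These were treated above.

(b) By (3.1), we may assume $\operatorname{osc}\lambda\lesssim(N/\varphi)^{1/2}$, at the cost of a factor $K^{1/2}/m$ in $\Lambda_4^4$. Then (4.4) applies.

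Let $A$ be the left side of (4.2) divided by $\omega$. It is affine in $(n,\kappa)$. Put $\beta=m\varphi^{-2}$, so that $1\lesssim\beta\lesssim N$. By (4.2),
$$A=\lambda+O(\beta^2/N),\qquad\text{hence}\qquad E=A^2+O(\beta^2).$$
Apply (3.3) on $\mathbb T^3$ to $(A/N,E/N^2)$, with $h(\eta)=\eta^2$ and $\delta=\beta/N$. This gives pieces with $\operatorname{osc}\lambda\lesssim m\varphi^{-2}$. By (3.1) and part (a), each piece has $\Lambda_4^4\lesssim mN^\varepsilon$. The total is $(K^{1/2}/m)\cdot mN^\varepsilon$. ∎

## 5. Linear estimates

**Proposition 6.** *Let $u$ be as in (2.3), with modes in $\Gamma\subset\Gamma(N,\varphi)$. Then*
$$\|u\|_{L^4}^4\lesssim N^\varepsilon(N/\varphi)^{1/2}\|c\|^4. \tag{5.1}$$
*Suppose also that $\operatorname{osc}\lambda\lesssim\varphi^{-2}$ and $\operatorname{osc}n+\operatorname{osc}\lambda\lesssim M$. Then*
$$\|u\|_{L^q_rL^6_z}\lesssim_qM^\varepsilon\varphi^{2/q-1}\|c\|\qquad(2\le q<4), \tag{5.2}$$
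$$\|u\|^4_{L^4(\{1-r\le w\})}\lesssim M^\varepsilon w^{1/2}\varphi^{-3}\|c\|^4\qquad(w\le\varphi^2/8). \tag{5.3}$$

Since $\varphi\gtrsim N^{-1/3}$, estimate (5.1) already gives the $L^4$ bound with loss $1/6+\varepsilon$.

### Step 1. Decomposition by distance from the caustic $r=y$

For a half-open dyadic interval $Y\subset[0,1)$, set
$$\ell=|Y|,\qquad\rho=\sup Y,\qquad\psi=(\ell/\rho)^{1/2},\qquad D=N\ell\psi,\qquad r_Y=\rho+\ell.$$
Passing to the parent $\hat Y$ multiplies $D$ by a factor between $2$ and $2^{3/2}$. Call $Y$ *terminal* if it is maximal subject to $D\le1$. The terminal intervals partition $[0,1)$, and they have $D\sim1$.

For each $Y\ne[0,1)$ that contains a terminal interval, put
$$I_Y=[r_Y,r_{\hat Y})\cap[0,1]\subset[\rho+\ell,\rho+3\ell].$$
Let $\Gamma_Y$, $c_Y$ and $u_Y$ denote the restrictions to modes with $y\in Y$. Telescoping along ancestors gives
$$u=\sum_{Y\text{ terminal}}\mathbf 1_{r<r_Y}u_Y+\sum_Y\mathbf 1_{I_Y}(r)\,u_Y. \tag{5.4}$$
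Every nonzero term satisfies
$$D\gtrsim1,\qquad N^{-1}\lesssim\ell\lesssim\varphi^2,\qquad\psi\lesssim\varphi. \tag{5.5}$$
Indeed, terminal intervals have $\ell\lesssim N^{-2/3}$, and $I_Y\neq\emptyset$ forces $\ell\le1-\rho\le\varphi^2$. Also $\rho\sim1$ unless $\varphi=1$.

Let $y\in Y$ and $r=\rho+\ell+2\ell s$, with $s\in[0,1]$. Then $r-y\sim\ell$ and $r\sim\rho$, so $1-y^2/r^2\sim\psi^2$. By (2.4) and (2.6),
$$R_\xi(r)=\varphi^{-1/2}(\rho\ell)^{-1/4}\sum_\pm b_\xi^\pm(s)e^{\pm i\Phi_\xi(s)},\qquad\Phi_\xi'(s)=2\ell\sqrt{\lambda^2-n^2/r^2},$$
where $\Phi_\xi=S_n(\lambda r)$ and $\|b^\pm_\xi\|_{C^1}\lesssim1$.

If $Y$ is terminal, then $1+n\sim N\rho\sim(N\ell)^3$. For $r<r_Y$, estimates (2.2) and (2.6) give
$$|R_\xi(r)|\lesssim\varphi^{-1/2}(\rho\ell)^{-1/4}e^{-c\operatorname{dist}(r,Y)/\ell}.$$

Suppose that for some $p$ and $B$ we have $\Lambda_p(\Gamma_Y)\le B$ in the terminal terms, and
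$$\Big\|\sum_{\Gamma_Y}c_\xi b_\xi^\pm e^{i\gamma_\xi\cdot z\pm i\Phi_\xi}\Big\|_{L^p(\mathbb T^2\times[0,1])}\le B\|c_Y\| \tag{5.6}$$
in the others. For fixed $\ell$, the intervals $I_Y$ have bounded overlap and the exponential weights have bounded sum. Each has $r\,dr$-mass $O(\rho\ell)$. So any sum $u^\ell$ of terms of (5.4) with $|Y|=\ell$ satisfies
$$\|u^\ell\|^q_{L^q_rL^p_z}\lesssim B^q\varphi^{-q/2}\sum_Y(\rho\ell)^{1-q/4}\|c_Y\|^q\qquad(2\le q\le p), \tag{5.7}$$
where $Y$ runs over the intervals that occur in $u^\ell$.

### Step 2. Proof of (5.1)

We show that for $p=4$ one can take $B^4\lesssim N^\varepsilon K^{1/2}$. Then (5.7) with $q=4$, summed over $O(\log N)$ lengths, gives (5.1), because $\varphi^{-2}K^{1/2}=(N/\varphi)^{1/2}$.

On $\Gamma_Y$ we have $E=n^2/\rho^2+O(N^2\psi^2)$. At each fixed $s$, apply (3.3) for the parabola to $(n/(N\rho),E/N^2)$, with $\delta=\psi$. We may thus assume that $|n-n_0|\lesssim N\rho\psi$ for some $n_0\lesssim N\rho$. Introduce the bounded affine coordinates
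$$\eta_1=\frac{n-n_0}{N\rho\psi},\qquad\eta_2=\frac{E-(2n_0n-n_0^2)/\rho^2}{N^2\psi^2}.$$

We claim that, at cost $N^\varepsilon$, it suffices to bound $\Lambda_4$ on sets where $\eta$ lies in a square of side $O(D^{-1/2})$. If $D$ is bounded, and in particular for terminal terms, there is nothing to prove. If $D$ is large, put
$$P(s,\eta)=\frac{E-n^2/r^2}{N^2\psi^2}=\eta_2-\eta_1^2+\frac{n^2(\rho^{-2}-r^{-2})}{N^2\psi^2}.$$
This is a polynomial in $\eta$ whose coefficients are bounded in $C^1_s$. It satisfies $\partial_{\eta_2}P=1$ and $\partial^2_{\eta_1}P=-2\rho^2/r^2$.

At the modes, $P\sim1$ for all $s$. We can therefore cover the modes by $O(1)$ squares on which $P\sim1$. On these squares,
$$v\cdot(\nabla_\eta^2\sqrt P)\,v=-\frac{\rho^2v_1^2}{r^2P^{1/2}}-\frac{(v\cdot\nabla_\eta P)^2}{4P^{3/2}}\sim-|v|^2.$$
Since $\Phi_\xi'=2D\sqrt P+O(1)$, Lemma 3 with $d=2$ proves the claim.

On a square of side $O(D^{-1/2})$,
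$$\operatorname{osc}n\lesssim N\rho\psi D^{-1/2},\qquad\operatorname{osc}(\lambda^2-n^2/\rho^2)\lesssim N^2\psi^2D^{-1/2}.$$
It follows that
$$\operatorname{osc}\lambda\lesssim N\psi D^{-1/2},\qquad\operatorname{osc}y\lesssim\ell D^{-1/2}.$$
For the second bound, use $y=n/\lambda$ if $Y=[0,\ell)$. Otherwise use $y\sim\rho$ and $1-y^2/\rho^2=(\lambda^2-n^2/\rho^2)/\lambda^2$.

Set $m=N\varphi\ell D^{-1/2}$. By (5.5),
$$m=(\varphi/\psi)D^{1/2}\gtrsim1,\qquad m^2=N\varphi^2\rho\psi\lesssim K,\qquad N\varphi/m=N\psi D^{-1/2}.$$
Lemma 5(b) now gives $\Lambda_4^4\lesssim N^\varepsilon K^{1/2}$, as required.

### Step 3. Proof of (5.2) and (5.3)

We show that for $p=6$ one can now take $B\lesssim M^\varepsilon$. Note that
$$\ell D^{-1/2}=(\rho\psi/N)^{1/2}\lesssim(\varphi/N)^{1/2}.$$
So Lemma 5(a) applies to every subset of $\Gamma_Y$ with $\operatorname{osc}y\lesssim\ell D^{-1/2}$. This settles the case of bounded $D$.

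Let $D$ be large, and define $\lambda_0$ and $\tilde y$ from a mode of $\Gamma_Y$. By (4.3) and (5.5),
$$|y-\tilde y|\lesssim(N\varphi)^{-1}\lesssim\ell/D.$$
Put
$$\eta=\tilde y/\ell,\qquad h(s,\eta)=\frac{2\lambda_0}{N\psi}\sqrt{1-\ell^2\eta^2/r^2}.$$
Since $r-\ell\eta\sim\ell$ and $r+\ell\eta\sim\rho$, the derivatives of $h$ are bounded and $\partial_\eta^2h\sim-1$. Moreover,
$$\Phi_\xi'-Dh(s,\eta_\xi)=O\big(\ell\psi\operatorname{osc}\lambda+D|y-\tilde y|/\ell\big)=O(1).$$
The values of $\eta$ lie in an interval of length $\delta_0\lesssim M/(N\ell)+1/D\lesssim M/D$. Hence $D\delta_0^2\lesssim M^2$. Lemma 3 with $d=1$, followed by Lemma 5(a), gives $B\lesssim M^\varepsilon$.

For $q<4$, estimate (5.7) gives
$$\|u^\ell\|_{L^q_rL^6_z}\lesssim M^\varepsilon\varphi^{-1/2}\ell^{1/q-1/4}\|c\|.$$
Summing the geometric series over $\ell\lesssim\varphi^2$ proves (5.2).

On $1-r\le\varphi^2/8$ we have $r-y\ge\varphi^2/8$. So only terms with $\ell\sim\varphi^2$ and $\rho\sim1$ contribute there. On this region, (5.7) with $q=6$ gives $\|u\|_6^6\lesssim M^\varepsilon\varphi^{-4}\|c\|^6$. On $1-r\le w$, estimate (2.7) gives $\|u\|_2^2\lesssim w\varphi^{-2}\|c\|^2$. The inequality $\|u\|_4^4\le\|u\|_2\|u\|_6^3$ now proves (5.3). ∎

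## 6. Proof of the bilinear estimate

Let $u,v$ be of the form (2.3), with frequencies $N\ge M$ and coefficients of norm at most one. We may assume that $N$ and $M$ are dyadic.

If $N<8M$, then (1.2) follows from Hölder's inequality and (5.1). So assume $N\ge8M$. By splitting and reflection, we may assume that $n\ge0$ in $u$, and that $n$ has a fixed sign in $v$.

### Reduction to two classes

By (2.6), the bound $|J_n'|\le1$ and the boundary condition, we have $|v|\lesssim M^3(1-r)$. By (2.10), the part $u_\varphi$ of $u$ in $\Gamma(N,\varphi)$ therefore satisfies $\|u_\varphi v\|_2\lesssim M^3\varphi$. So the classes with $\varphi\le M^{-3}$ contribute $O(1)$ in total.

Only $O(\log M)$ classes remain for each factor. We may thus assume that $u$ has modes in $\Gamma(N,\varphi)$ with $\varphi>M^{-3}$, and that $v$ has modes in $\Gamma(M,\chi)$ or its reflection. Recall that $\chi\gtrsim M^{-1/3}$.

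### Localization by transversality

Suppose that $\gamma_1+\gamma_2=\gamma_1'+\gamma_2'$, where the indices $1$ and $2$ refer to modes of $u$ and $v$. Put $\delta n=|n_1-n_1'|$ and $\delta E=|E_1-E_1'|$. Clearly $\delta n\lesssim M$ and $\delta E\lesssim M^2$.

If $\varphi\le1/2$, then $n_1+n_1'\ge N$, while $|n_2+n_2'|\le4M$. Also
$$E_1=n_1^2+O(N^2\varphi^2),\qquad E_2=n_2^2+O(M^2\chi^2).$$
Comparing the two expressions for $\delta E$ gives $N\,\delta n\lesssim N^2\varphi^2+M^2\chi^2$. Hence
$$\delta E\lesssim M\,\delta n+M^2\chi^2\lesssim MN\varphi^2+M^2\chi^2.$$
The resulting bound on $\delta E$ is trivially true for $\varphi=1$ as well. Put
$$a=\min\Big(\frac{M^2}N,\ M\varphi^2+\frac{M^2\chi^2}N\Big).$$
Split $u$ into pieces $u_\square$ using rectangles of size $M\times Na$ in the $(n,E)$-plane. For each $r$, the products $u_\square v$ have boundedly overlapping Fourier supports in $z$. We may therefore assume that the modes of $u$ satisfy
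$$\operatorname{osc}n\le M,\qquad\operatorname{osc}\lambda\lesssim a\le M.$$

Define $X=M^{5/6}\chi^{1/2}$, so that
$$X\gtrsim M^{2/3},\qquad X\,(M/\chi)^{1/2}=M^{4/3}. \tag{6.1}$$

### Case 1: $\varphi^{-2}\ge X$

Since $1/N\lesssim\varphi^3$,
$$a\varphi^2\lesssim M\varphi^4+M^2\chi^2\varphi^5\le MX^{-2}+M^2\chi^2X^{-5/2}\lesssim1.$$
So (5.2) applies, and gives $\|u\|_{L^2_rL^6_z}\lesssim M^\varepsilon$.

By (2.9) for $u$ and the bound $|v|\lesssim M$, the region $1-r\ge2M^\varepsilon\varphi^2$ contributes $O(1)$. In the remaining region, $1-r\lesssim M^{\varepsilon-2/3}$. There (2.8) and (4.1) give
$$\|v(\cdot,r)\|_{L^3_z}\lesssim M^{\varepsilon}\chi^{-1}(M\chi^3)^{1/3}=M^{1/3+\varepsilon}.$$
Hölder's inequality in $z$ proves (1.2).

### Case 2: $\varphi^{-2}<X$

By (2.9) for $v$, we may restrict to the layer $\Omega=\{1-r\le w\}$, where $w=2M^\varepsilon\chi^2$. The complement contributes $O(1)$.

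Choose $q<4$ close to $4$, and let $1/q+1/\tilde q=1/2$. Interpolating (5.1) with $|v|\lesssim M$ gives
$$\|v\|^4_{L^{\tilde q}_rL^4_z}\lesssim M^\varepsilon(M/\chi)^{1/2}.$$
By (6.1) and Hölder's inequality, it remains to prove
$$\|u\|^4_{L^q_rL^4_z(\Omega)}\lesssim M^\varepsilon X. \tag{6.2}$$

Use (3.1) at each $r$, followed by Minkowski's inequality, to split $u$ into $O(1+a\varphi^2)$ pieces with $\operatorname{osc}\lambda\lesssim\varphi^{-2}$. Apply (5.3) to the pieces if $w\le\varphi^2/8$. Otherwise $\chi/\varphi\gtrsim M^{-\varepsilon}$, and we apply (5.2). In both cases,
$$\|u\|^4_{L^q_rL^4_z(\Omega)}\lesssim M^\varepsilon(\varphi^{-2}+a\vartheta),\qquad\vartheta=\min(1,\chi/\varphi).$$

If $N\ge M^2$, then $a\le1$ and (6.2) follows. If $N<M^2$, then (5.1) gives the further bound $M^\varepsilon(N/\varphi)^{1/2}$. It thus suffices to show that
$$\min\big(a\vartheta,(N/\varphi)^{1/2}\big)\lesssim X.$$
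We have $a\vartheta\le M^2\chi^2/N+\min(M\varphi\chi,M^2/N)$ and $(N/\varphi)^{1/2}\lesssim N^{2/3}$. Bounding minima by geometric means,
$$\min\Big(\frac{M^2\chi^2}N,N^{2/3}\Big)\le\Big(\frac{M^2\chi^2}N\Big)^{2/5}N^{2/5}=(M\chi)^{4/5}\le X,$$
and
$$\min\Big(M\varphi\chi,\frac{M^2}N,\Big(\frac N\varphi\Big)^{1/2}\Big)\le\Big(M\varphi\chi\cdot\frac{M^2}N\cdot\frac N\varphi\Big)^{1/4}=M^{3/4}\chi^{1/4}\lesssim X.$$
The last inequality is exactly $\chi\gtrsim M^{-1/3}$. This proves (6.2), and hence (1.2). ∎

## 7. Sharpness and well-posedness

### Sharpness in Theorem 1

Let $e$ be the normalized eigenfunction of the mode $(n,1)$. By (2.1), it has $\varphi\sim\lambda^{-1/3}$. By (2.10), half of its mass lies in an annulus of area $O(\lambda^{-2/3})$. Hence $\|e\|_4\gtrsim\lambda^{1/6}$. Since $|e^{it\Delta}e|=|e|$, the choice $f=g=e$ shows that both exponents are optimal. This is the classical whispering gallery example used in [5].

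### Proof of Theorem 2

We follow the scheme of [7, 15]. Put $\|u\|_{X^{s,b}}=\|e^{-it\Delta}u\|_{H^b(\mathbb R;H^s)}$, and let $X^{s,b}_T$ be the space of restrictions to $[-T,T]$. Fix $\sigma$ with $1/3<\sigma<s$.

By the transference principle [7, §2], estimate (1.2) implies
$$\|uv\|_{L^2(\mathbb R\times\mathbb D)}\lesssim M^{1/3+\varepsilon}\|u\|_{X^{0,b}}\|v\|_{X^{0,b}}$$
for every $b>1/2$, when $u,v$ have frequencies $N\ge M$. Bernstein's inequality and the embedding $X^{0,1/4}\subset L^4_tL^2_x$ give the same bound with constant $M$ and $b=1/4$. By interpolation, for all $b'<1/2$ sufficiently close to $1/2$,
$$\|uv\|_{L^2}\lesssim M^\sigma\|u\|_{X^{0,b'}}\|v\|_{X^{0,b'}}. \tag{7.1}$$
Choose such a $b'$ with $2b'>\max(s,1+\sigma-s)$, and then choose $b\in(1/2,1-b')$. We claim that
$$\|u_1\overline{u_2}u_3\|_{X^{s,-b'}}\lesssim\prod_{j=1}^3\|u_j\|_{X^{s,b}}. \tag{7.2}$$

Pair the left side with $u_0\in X^{-s,b'}$, and decompose each $u_j$ into dyadic frequencies $N_j$. Let $\mathcal I$ be one of the resulting integrals. The positions of the conjugates play no role below, so assume $N_1\ge N_2\ge N_3$.

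*Suppose that $N_0\le8N_1$.* By (7.1),
$$|\mathcal I|\le\|u_0u_2\|_2\|u_1u_3\|_2\lesssim(N_2N_3)^\sigma\prod_{j=0}^3\|u_j\|_{X^{0,b'}}.$$
After inserting the Sobolev weights, the factor becomes $(N_0/N_1)^s(N_2N_3)^{\sigma-s}$. We sum geometrically in $N_2,N_3$, and by Schur's test in $N_0,N_1$.

*Suppose that $N_0>8N_1$.* The signed sum of the four eigenvalues has modulus greater than $N_0^2/2$. So we may restrict one factor to $|\tau+\lambda^2|\ge N_0^2/8$, where $\tau$ is the time frequency. Estimate that factor in $L^2$, which gains $N_0^{-2b'}$.

At least one of $u_2,u_3$ remains. Estimate it in $L^\infty$, at cost at most $N_2$. Apply (7.1) to the last two factors. This gives
$$|\mathcal I|\lesssim N_0^{-2b'}N_1^\sigma N_2\,\|u_0\|_{X^{0,b'}}\prod_{j=1}^3\|u_j\|_{X^{0,b}}.$$
With the Sobolev weights, the factor is at most $N_0^{s-2b'}N_1^{1+\sigma-2s}$. By the choice of $b'$, this is $\lesssim N_0^{-\delta}$ for some $\delta>0$. The sum converges, and (7.2) follows.

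The standard linear estimates [9] state that, for $T\le1$,
$$\Big\|e^{it\Delta}f+\int_0^te^{i(t-t')\Delta}F(t')\,dt'\Big\|_{X_T^{s,b}}\lesssim\|f\|_{H^s}+T^{1-b-b'}\|F\|_{X_T^{s,-b'}}.$$
By (7.2), the Duhamel map for (1.1) is a contraction on a ball of radius $CR$ in $X_T^{s,b}$, provided $T^{1-b-b'}R^2$ is small. Applied to differences, the same estimates give Lipschitz dependence on the data. Applied on successive short intervals, they give uniqueness in all of $X^{s,b}_T$. ∎
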